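\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Cp}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bM}{\mathbf M}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\hs}{\mathrm{hs}}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}

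\title{\bf Singularities of the density of states\\ of log-concave random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a real symmetric or complex Hermitian $N\times N$ random matrix with density proportional to $e^{-NV(H)}$, where $V$ is any function whose Hessian lies between two positive constants. We assume no independence, decay of correlations, invariance or analyticity. If the means of $H$ and of its resolvent are bounded, we show that every limiting eigenvalue distribution has a $1/3$-H\"older continuous density, is supported on finitely many intervals, and vanishes on its support only at square root edges and cubic root cusps. With high probability no eigenvalue stays away from the support. For exchangeable ensembles the support is a single interval and there are no cusps.

This classification was known for ensembles governed by a Dyson equation with linear self-energy. No such equation is available here. We replace it by a two-sided inequality for the expected resolvent, which follows from convexity and is preserved by stochastic localization.
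\end{abstract}

\noindent{\bf AMS Subject Classification (2020):} 60B20, 15B52, 52A23.

\section{Introduction}

Consider an $N\times N$ real symmetric or complex Hermitian random matrix $H$ with law
\begin{equation}\label{model}
\mathcal Z^{-1}e^{-NV(H)}\,\dd H,\qquad 0<\alpha\le \nabla^2V\le\beta .
\end{equation}
The constants $\alpha,\beta$ do not depend on $N$. Otherwise $V=V_N$ is an arbitrary function of the matrix entries. We study the limiting eigenvalue density $\rho$ near the points where it approaches zero. Our main result, Theorem~\ref{thm:main}, shows under two boundedness conditions that there are finitely many such points, and that each is a square root edge or a cubic root cusp.

This dichotomy was established by Ajanki, Erd\H os and Kr\"uger \cite{AEK} for the quadratic vector equation $-1/m=z+a+Sm$, which describes matrices with independent entries and a variance profile. Alt, Erd\H os and Kr\"uger \cite{AltEK} extended it to bounded solutions of the matrix Dyson equation
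\begin{equation}\label{MDE}
-M^{-1}=z-\E H+\mathcal S[M],\qquad \mathcal S[X]=\E\,(H-\E H)X(H-\E H).
\end{equation}
This equation describes correlated ensembles under decay conditions on the cumulants of the entries \cite{EKS}, and its shape analysis underlies the proofs of edge and cusp universality \cite{AEKS,EHR}. There are related results for non-symmetric vector equations \cite{HSX} and for free additive convolutions \cite{Biane,Mor}. All these proofs start from an exact analytic equation.

For \eqref{model} there is no such starting point. Cumulants of all orders can contribute to the limit, so \eqref{MDE} is false in general. This happens already for the invariant ensembles $V=\Tr U(H)$. Their singularities are classified by potential theory \cite{DKM,KM}, and they have no cubic cusps. For a polynomial $U$ and an external source with two eigenvalues, the complex Hermitian case has been analysed through vector equilibrium problems and spectral curves \cite{BDK,MFS}. For invariant multi-matrix models with suitably convex potentials, Guionnet and Shlyakhtenko \cite{GS} proved connectedness of spectra and convergence of norms. Log-concavity has also been combined with independent rows or with unconditionality to recover the classical limit laws \cite{PP,AC}. We know of no earlier classification of singularities for the general ensemble \eqref{model}. Our result shows that the dichotomy of \cite{AEK} does not depend on the algebraic form of \eqref{MDE}.

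The main new tool is a variance inequality. Let $G=(H-z)^{-1}$ and let $\avg{\cdot}$ be the normalized trace. For a unit vector $e$, the Poincar\'e inequality bounds the variance of $Ge$ in terms of $\E|Ge|^2$. Near the spectrum this gives no information. We show that the expectation can be moved inside:
\begin{equation}\label{keyintro}
\Var (Ge)\le \alpha^{-1}\,\E\avg{G^*G}\;|\E\, Ge|^2+o(1).
\end{equation}
The proof uses the localization method of Lov\'asz and Simonovits \cite{LS}, in the version with many constraints due to Fradelizi and Gu\'edon \cite{FG}. Together with a reverse bound, \eqref{keyintro} replaces the imaginary part of \eqref{MDE}. We apply it to the conditional laws of $H$ given increasingly accurate noisy observations. This is Eldan's stochastic localization \cite{Eldan}, in the form described in \cite{EM}. The result is a family of approximate Dyson equations with decreasing errors. By adapting the accuracy of the observation to the spectral scale, we obtain a cubic equation on every scale. These equations take over the role of the single cubic equation in \cite{AEK,AltEK}.

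Our results concern the limiting density and the location of the spectrum. We do not treat local eigenvalue statistics. Also, \eqref{model} forces all variances to be of order $1/N$, so the variance profiles with zero blocks that are allowed in \cite{AEK} are not covered.

\section{Main result}

Let $b=1$ in the real symmetric case and $b=2$ in the complex Hermitian case. Gradients and Hessians refer to the scalar product $(X,Y)=\frac b2\Tr XY$, so that $V(H)=\frac12(H,H)$ gives the GOE or the GUE. We write $\avg X=N^{-1}\Tr X$ and $|X|=(X^*X)^{1/2}$. The operator norm is $\norm X$, and $\Cp$ is the upper half-plane. Put
\[
G(z)=(H-z)^{-1},\qquad M(z)=\E\,G(z).
\]
We use three assumptions, with constants independent of $N$.
\begin{enumerate}
\item[\bf(A)] \emph{Uniform convexity and smoothness:} $V$ is of class $C^2$ and $0<\alpha\le\nabla^2V\le\beta$.
\item[\bf(B)] \emph{Bounded mean:} $\sup_N\norm{\E H}<\infty$.
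\item[\bf(C)] \emph{Bounded expected resolvent:} $\sup_{z\in\Cp}\limsup_{N\to\infty}\avg{|M(z)|^8}<\infty$.
\end{enumerate}
Under (A) and (B), Gaussian concentration \cite{Ledoux} and a net argument give $\mathbb P(\norm H>C)\to0$ for some $C$, and linear eigenvalue statistics concentrate. Hence every subsequence has a further subsequence along which the empirical eigenvalue distribution converges weakly in probability to a deterministic, compactly supported measure $\rho$. We fix any such subsequence and take all limits in $N$ along it. Let
\[
m(z)=\int\frac{\rho(\dd x)}{x-z}.
\]

\begin{remark}
Assumption (C) is a weak form of the boundedness of the solution of \eqref{MDE} that is assumed in \cite{AltEK} and derived from regularity of the data in \cite{AEK}. It involves only fixed $z$ as $N\to\infty$. The same bound with exponent $2$ in place of $8$ always holds, see \eqref{n2}.
\end{remark}

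\begin{remark}
Neither inequality in (A) can be dropped, and neither can (C). Non-convex invariant ensembles can have zeros of order $2$ and edges of order $5/2$ \cite{DKM,KM}. Without the upper bound one can approximate a hard wall, at which the density blows up. Without (C), deformed Gaussian ensembles have edges of arbitrarily high order \cite{LeeS}.
\end{remark}

\begin{theorem}[Regularity and singularities of the density]\label{thm:main}
Assume (A), (B) and (C). Then $m$ extends to a uniformly $1/3$-H\"older continuous function on $\overline\Cp$, and $\rho$ has the $1/3$-H\"older continuous density $\rho(x)=\pi^{-1}\im m(x)$. The set
\[
\fS=\{x\in\R:\rho(x)>0\}
\]
is a finite union of bounded open intervals. For every $x_0\in\partial\fS$ there are $c,\gamma>0$ such that one of the following holds.
\begin{description}
\item[Cusp] $\rho(x_0+\omega)=c\,|\omega|^{1/3}+O(|\omega|^{1/3+\gamma})$ as $\omega\to0$.
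\item[Edge] For one choice of sign, $\rho(x_0\pm\omega)=c\,\omega^{1/2}+O(\omega^{1/2+\gamma})$ and $\rho(x_0\mp\omega)=0$ for small $\omega>0$.
\end{description}
\end{theorem}

Without (C) the H\"older estimate still holds up to a logarithm, see Proposition~\ref{prop:reg}. In the presence of symmetries (C) need not be checked.

\begin{theorem}[Symmetric ensembles and single interval support]\label{thm:sym}
Assume (A) and (B). Suppose that the law of $H$ is invariant under conjugation by a group of unitary matrices whose commutant has dimension bounded in $N$. Then the conclusions of Theorem~\ref{thm:main} hold. If the group is irreducible, or is the group of all permutation matrices, then $\fS$ is a single interval. In that case there are two square root edges and no cusps.
\end{theorem}

\begin{theorem}[Absence of outliers]\label{thm:out}
Assume (A), (B) and $\sup_{z\in\Cp}\limsup_N\norm{M(z)}<\infty$. Then for every $d>0$,
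\[
\mathbb P\big(\operatorname{Spec}H\subset\supp\rho+(-d,d)\big)\to1 .
\]
\end{theorem}

\section{Applications}

\subsection{Gaussian and Gaussian divisible matrices}
A Gaussian matrix satisfies (A) if its covariance operator lies between $1/(\beta N)$ and $1/(\alpha N)$. In this case we recover the dichotomy of \cite{AEK,AltEK}, and both types of singularity occur \cite{BH}. More generally, let $X$ be such a Gaussian matrix conditioned on an arbitrary convex set of positive measure. Let $W$ be an independent GOE or GUE matrix. Then $X+\varepsilon W$ satisfies (A), with constants $(\alpha^{-1}+\varepsilon^2)^{-1}$ and $\varepsilon^{-2}$.

\subsection{Matrix models with an external source}
Let $V=\frac b2\Tr(U(H)-AH)$, where $U\in C^2(\R)$, $\alpha\le U''\le\beta$ and $\norm A\le C$. Then (A) holds. To check (B), let $e$ be a unit eigenvector of $\E H$ with eigenvalue $\lambda$. The Poincar\'e inequality gives $\E|(H-\lambda)e|^2\le C$. Since $\E\,U'(H)=A$, this bounds $U'(\lambda)$ and hence $\lambda$.

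If $A$ has a bounded number of distinct eigenvalues, Theorem~\ref{thm:sym} applies, with the group of unitary or orthogonal matrices commuting with $A$. So only square root edges and cubic root cusps occur, in both symmetry classes. In particular, the exponent $5/3$ in the classification of \cite{MFS} does not occur for these potentials.

\subsection{Mixed entrywise and spectral interactions}
In the real symmetric case let
\[
V(H)=\tfrac12\Tr U(H)+\frac1N\sum_{i\le j}u\big(\sqrt N H_{ij}\big),
\]
with even $C^2$ functions satisfying $\alpha\le U''\le\beta$ and $0\le u''\le\beta$. In general this ensemble is not orthogonally invariant and does not have independent entries. It is centered and invariant under signed permutations, so $M(z)$ is scalar and tends to $m(z)$, which is bounded by \eqref{n2}. By Theorems~\ref{thm:sym} and~\ref{thm:out}, $\rho$ is supported on one interval with square root edges, and the extreme eigenvalues converge to its endpoints.

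\section{Bounds on the self-energy}

From now on (A) and (B) are in force, and by rescaling $\alpha=1$. Assumption (C) is used only where stated.

\begin{notation}
We write $f\lesssim g$ if $f\le Cg$ with a constant independent of $N$, of $z$ and of the time $t$ introduced below, and $f\sim g$ if $f\lesssim g\lesssim f$. Constants $C_\eta$ and errors $O_\eta(\cdot)$ may depend on $\eta=|\im z|$. For a random vector, $\Var u=\E|u-\E u|^2$. For $z\in\Cp$ put
\[
v=\im m(z),\qquad J=\frac\eta v=\Big(\int\frac{\rho(\dd x)}{|x-z|^2}\Big)^{-1},\qquad \Lambda=1+\log(1+1/J).
\]
\end{notation}

Let $(E_a)$ be an orthonormal basis of our space of matrices, and let $\partial_a$ be the derivative in direction $E_a$. Then
\begin{equation}\label{basis}
\sum_aE_aXE_a=\Tr X+(2-b)X^{\mathsf T},\qquad \sum_a\Tr(E_aX)E_a=X+(2-b)X^{\mathsf T}.
\end{equation}
In particular $\sum_a|XE_ay|^2\le2\norm X_\hs^2|y|^2$, where $\norm X_\hs^2=\Tr X^*X$.

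We call a probability measure \emph{$s$-convex} if it has a density $\exp(-\frac{sN}2(H,H)-\phi(H))$ on some affine subspace, with $\phi$ convex and $(-\infty,\infty]$-valued. Such a measure satisfies the Poincar\'e inequality \cite{BL}
\begin{equation}\label{PI}
\Var f\le\frac1{sN}\,\E\sum_a|\partial_af|^2,
\end{equation}
where it suffices to sum over an orthonormal basis of directions in that subspace.

\begin{proposition}[Variance of the resolvent]\label{prop:var}
Let $H$ have density proportional to $e^{-NV}$ with $1\le s\le\nabla^2V\le s'$. Let $z\in\C\setminus\R$ and $K=\E\avg{G^*G}$. Then, with a constant depending only on $\eta$,
\begin{equation}\label{var}
\frac1{s'}\big(KM^*M-C_\eta N^{-1/2}\big)\le\E[G^*G]-M^*M\le\frac1s\big(KM^*M+C_\eta N^{-1/2}\big).
\end{equation}
\end{proposition}

For the upper bound we reduce the number of random variables from order $N^2$ to order $N$. The following lemma is a variant of the localization theorem of \cite{FG}. Its short proof is in Appendix~\ref{app:needle}.

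\begin{lemma}[Reduction of dimension]\label{lem:needle}
Let $\mu$ be a compactly supported $s$-convex measure and let $f$ be continuous with values in $\R^D$. There is an $s$-convex measure $\nu$, compactly supported in an affine subspace of dimension at most $D$, with $\int f\,\dd\nu=\int f\,\dd\mu$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:var}]
Fix a unit vector $e$ and put $u=Ge$, $y=\E u$ and $u^\circ=u-y$. We have to compare $\Var u$ with $K|y|^2$.

\emph{Upper bound.} Since $G$ is bounded, we may condition on a large ball and let its radius tend to infinity at the end. Apply Lemma~\ref{lem:needle} to $f=(Ge,|Ge|^2,\avg{G^*G})$. This preserves $y$, $\Var u$ and $K$. So we may assume that $H=A+Z$ is $s$-convex, where $A$ is deterministic, $\E Z=0$, and $Z$ lies in the span of $E_1,\dots,E_D$ with $D\le2N+2$. By \eqref{PI}, \eqref{basis} and $\partial_au=-GE_au$, we have for deterministic $X$
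\[
\E\norm Z_\hs^2\le\frac Cs,\qquad \E|Xu^\circ|^2\le\frac{C_\eta}{sN}\norm X_\hs^2 .
\]
We apply \eqref{PI} once more, now using that there are only $D$ directions:
\begin{equation}\label{quad}
\Var(Zu^\circ)\le\frac1{sN}\sum_{a\le D}\E|E_au^\circ-ZGE_au|^2
\le\frac{C_\eta}{sN}\Big(\frac D{sN}+\E\norm Z_\hs^2\Big)\le\frac{C_\eta}{s^2N}.
\end{equation}
Let $G_A=(A-z)^{-1}$. Centering the identity $u=G_Ae-G_AZu$ gives
\[
u^\circ=-G_AZy-G_A\big(Zu^\circ-\E Zu^\circ\big).
\]
The second term is controlled by \eqref{quad}. The first is linear in $Z$, so
\[
\E|G_AZy|^2\le\frac1{sN}\sum_a|G_AE_ay|^2=\frac1s\big(\avg{G_A^*G_A}|y|^2+O_\eta(N^{-1})\big).
\]
Finally $|\avg{G_A^*G_A}-K|\le C_\eta N^{-1/2}\,\E\norm Z_\hs$. This proves the upper bound.

\emph{Lower bound.} We return to the original measure. Put $X_a=GE_ay$ and
\[
\psi=\sum_a\big((\partial_aV)X_a-N^{-1}\partial_aX_a\big).
\]
Integration by parts gives $\E\psi=0$ and
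\begin{align*}
\E\,u^*\psi&=-\frac1N\sum_a\E\,u^*E_aG^*GE_ay=-K|y|^2+O_\eta(N^{-1}),\\
\E|\psi|^2&=\frac1N\sum_{a,a'}\E\,(\partial_a\partial_{a'}V)X_a^*X_{a'}+\frac1{N^2}\sum_{a,a'}\E\,(\partial_{a'}X_a)^*\partial_aX_{a'}.
\end{align*}
In the first line we used \eqref{basis} and $\Var\avg{G^*G}=O_\eta(N^{-2})$. In the second line the first term is at most $s'(K|y|^2+O_\eta(N^{-1}))$. The last sum is $\sum_{a,a'}\E\,y^*E_aG^*E_{a'}G^*GE_aGE_{a'}y$, which is $O_\eta(N)$ by two applications of \eqref{basis}. Expanding $\E|u^\circ+\psi/s'|^2\ge0$ now proves the lower bound.
\end{proof}

\paragraph{Stochastic localization.}
Let $B$ be a standard Brownian motion in our space of matrices, independent of $H$. For $t\ge1$ put
\[
Y_t=(t-1)H+N^{-1/2}B_{t-1},\qquad T=t+\beta .
\]
We write $\E_t,\Var_t,\Cov_t$ for conditioning on $(Y_s)_{s\le t}$. The conditional law of $H$ has the potential
\[
V_t(H)=V(H)+\tfrac{t-1}2(H,H)-(Y_t,H),\qquad t\le\nabla^2V_t\le T .
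\]
Let $M_t(z)=\E_tG(z)$. This martingale starts at $M_1=M$ and converges to $G$. It satisfies the filtering equation
\begin{equation}\label{SDE}
\dd M_t=\sum_a\Gamma_a\,\dd W_a,\qquad \Gamma_a=\Cov_t\big(G,\sqrt N(H,E_a)\big),
\end{equation}
where the $W_a$ are independent standard Brownian motions \cite{Eldan,EM}.

Below, $o(1)$ denotes a uniformly bounded random matrix whose norm tends to zero in $L^1$ as $N\to\infty$, for fixed $z$ and uniformly for $t$ in compact sets. We have $\E_t\avg{G^*G}=1/J+o(1)$ and $\im M_t=\eta\,\E_tG^*G$. Thus Proposition~\ref{prop:var}, applied to the conditional law, gives
\begin{equation}\label{flat}
\Big(J+\frac1T\Big)M_t^*M_t+o(1)\le\frac{\im M_t}v\le\Big(J+\frac1t\Big)M_t^*M_t+o(1).
\end{equation}
Replacing $z$ by $\bar z$ gives the same bounds with $M_tM_t^*$.

\paragraph{The limit $N\to\infty$.}
To remove the errors $o(1)$, fix a free ultrafilter on our subsequence. Let $\cA$ be the algebra of uniformly bounded sequences of random matrices, with the trace $\avg X=\lim\E\avg{X_N}$ taken along the ultrafilter, modulo the sequences with $\avg{X^*X}=0$. This is the usual tracial ultraproduct. The norms $\norm X_p=\avg{|X|^p}^{1/p}$ on it obey H\"older's inequality. After truncation $H$ is an element of $\cA$, and $G(z)$ is its resolvent. The function $z\mapsto M_t(z)\in\cA$ is holomorphic on $\C\setminus\R$, and $\avg{M_t}=m$. In $\cA$ we define
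\[
n_p(t)=\avg{|M_t(z)|^p},\qquad n_p(\infty)=\avg{|G(z)|^p}=\int\frac{\rho(\dd x)}{|x-z|^p}.
\]
Assumption (C) will be used only in the form $\sup_zn_8(1)<\infty$.

\begin{proposition}[Approximate Dyson equation]\label{prop:dyson}
For $t\ge1$ there is a holomorphic function $\Xi_t:\C\setminus\R\to\cA$ with $\Xi_t(\bar z)=\Xi_t(z)^*$ such that
\begin{equation}\label{dyson}
-M_t(z)^{-1}=z+\frac{m(z)}T+\Xi_t(z).
\end{equation}
For $z\in\Cp$ we have
\begin{gather}
0\le\im\Xi_t\le\frac{\beta v}{t^2},\qquad \norm{\partial_z\Xi_t}\lesssim\frac v{t^2\eta},\label{Xi}\\
\frac t{1+Jt}\le n_2(t)\le\frac T{1+JT},\qquad \norm{M_t}\le\frac Tv,\qquad |m|\lesssim1.\label{n2}
\end{gather}
\end{proposition}

\begin{proof}
Since $H$ is bounded in $\cA$, both $\im G$ and $\im M_t$ are bounded below by a positive constant depending on $z\in\Cp$. So $M_t$ is invertible, and \eqref{dyson} defines $\Xi_t$. In $\cA$ the inequalities \eqref{flat} hold without errors and say that
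\[
\eta+v/T\le\im(-M_t^{-1})\le\eta+v/t .
\]
This gives the bounds on $\im\Xi_t$ and $\norm{M_t}$. The derivative bound follows from Harnack's inequality for $v$ and the formula
\[
\partial_z\Xi_t(z)=\frac\ii{\pi r}\int_0^{2\pi}e^{-\ii\theta}\im\Xi_t(z+re^{\ii\theta})\,\dd\theta,\qquad r=\eta/2 .
\]
The trace of \eqref{flat} gives the bounds on $n_2$, and $|m|^2\le n_2(1)$.
\end{proof}

\section{Regularity of the density}

The error $\Xi_t$ in \eqref{dyson} is nearly constant in $z$ when $t$ is large. To use this we must follow the moments of $M_t$ up to large times. Fix a small constant $J_0>0$ and put
\[
\kappa_t=v^2n_4(t)/t^3 .
\]
By \eqref{flat} we have $\kappa_t\lesssim\norm{\im M_t}_2^2/t$.

\begin{proposition}[Moment bounds]\label{prop:mom}
If $J\le J_0$ and $\Lambda\le t\le1/J$, then
\begin{equation}\label{klow}
\kappa_t\gtrsim\min\{1,\,v^2t\Lambda^{-2}\}.
\end{equation}
If in addition (C) holds, then
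\begin{equation}\label{RH}
n_8(t)\lesssim\Lambda^Ct^{-2}n_4(t)^3,\qquad n_8(\infty)\lesssim\Lambda^CJ^2n_4(\infty)^3.
\end{equation}
Under (C) we also have $n_4(\infty)\lesssim(1+1/J)^C$ for all $z\in\Cp$.
\end{proposition}

The proof rests on the following estimates for the coefficients in \eqref{SDE}. They are proved at the end of this section.

\begin{lemma}[Martingale coefficients]\label{lem:coef}
For all $t\ge1$,
\begin{equation}\label{crude}
\sum_a\Gamma_a^*\Gamma_a\le\frac Ct\min\Big\{1,\frac1{Jt}\Big\}M_t^*M_t+o(1).
\end{equation}
Write $\Gamma_a=\Gamma_a^0+R_a$ with $\Gamma_a^0=-t^{-1}N^{-1/2}M_tE_aM_t$. If $\Lambda\le t\le1/J$, then
\begin{equation}\label{fine}
\sum_aR_a^*R_a\le\frac{C\varepsilon_t^2}tM_t^*M_t+o(1),\qquad \varepsilon_t^2=t^{-1/2}+Jt+\frac\Lambda t.
\end{equation}
The same bounds hold for $\sum\Gamma_a\Gamma_a^*$ and $\sum R_aR_a^*$, with $M_tM_t^*$ on the right.
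\end{lemma}

On this range of times $\varepsilon_t\lesssim1$, and $\int_\Lambda^{1/J}\varepsilon_t\,\dd t/t\lesssim1$.

\begin{proof}[Proof of Proposition~\ref{prop:mom}]
Let $X$ be a Hermitian martingale with $\dd X=\sum_aA_a\dd W_a$ and eigenvalues $\lambda_k$. By It\^o's formula, the drift of $\Tr f(X)$ for $f\in C^2$ is
\begin{equation}\label{ito}
\frac12\sum_{k,l}\frac{f'(\lambda_k)-f'(\lambda_l)}{\lambda_k-\lambda_l}\sum_a|(A_a)_{kl}|^2,
\end{equation}
with entries taken in an eigenbasis. We use bold letters for the Hermitization $\mathbf X=\left(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right)$. For even $p$ we get
\[
\partial_t\E\avg{|M_t|^p}=Q_p(\Gamma):=\frac p2\sum_{i+j=p-2}\sum_a\E\avg{\mathbf\Gamma_a\bM_t^i\mathbf\Gamma_a\bM_t^j}.
\]
By \eqref{ito}, $Q_p$ is a non-negative quadratic form, bounded by $C_p\E\avg{\bM_t^{p-2}\sum_a\mathbf\Gamma_a^2}$. The functions $t\mapsto\E\avg{|M_t|^p}$ are Lipschitz uniformly in $N$. So the differential inequalities below pass to the limit $n_p$ and hold for almost every $t$.

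From \eqref{crude} we get $0\le t\,\partial_tn_p\lesssim\min\{1,(Jt)^{-1}\}n_p$ for $p=4,8$. Also $n_p(t)\to n_p(\infty)$, because $\norm{G-M_t}_2^2=1/J-n_2(t)\to0$. Hence
\begin{equation}\label{poly}
n_p(t)\le t^Cn_p(1),\qquad n_p(t)\le n_p(\infty)\lesssim n_p(\max\{1,1/J\}).
\end{equation}
This proves the last claim. It also shows that the second bound in \eqref{RH} follows from the first with $t=1/J$.

Now let $\Lambda\le t\le1/J$. Lemma~\ref{lem:coef} and the Cauchy--Schwarz inequality for $Q_p$ give, in the limit,
\[
|Q_p(\Gamma)-Q_p(\Gamma^0)|\lesssim\varepsilon_tn_p/t .
\]
To evaluate $Q_p(\Gamma^0)$, note that $M_t$ is a function of $Y_t$. Its derivative in direction $X$ is $N\Cov_t(G,(H,X))$, so by \eqref{PI} it is $C_\eta$-Lipschitz for $\norm\cdot_\hs$. The law of $Y_t$ satisfies a Poincar\'e inequality with constant $O(t^2/N)$. Therefore normalized traces of words in $M_t,M_t^*$ concentrate, and expectations of their products factorize. With \eqref{basis} we find in the limit
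\[
Q_p(\Gamma^0)=\frac p{2t^2}\sum_{i+j=p-2}\re(\sigma_{i+2}\sigma_{j+2}),\qquad
\sigma_k=\begin{cases}n_k,&k\text{ even},\\ \avg{M_t|M_t|^{k-1}},&k\text{ odd}.\end{cases}
\]
Here $|\sigma_k|\le n_k$, and $n_2=t(1+O(\varepsilon_t))$ by \eqref{n2}. Moreover $0\le\im\sigma_3=\avg{|M_t|^2\im M_t}\le2vn_4/t$ by \eqref{flat}, and $n_5^2\le n_4n_6\le n_3n_7$ by H\"older's inequality. Using $\re\sigma_3^2\ge-(\im\sigma_3)^2$, we obtain
\begin{equation}\label{ode}
t\,\partial_tn_4\ge(4-C\varepsilon_t-C\kappa_t)n_4,\qquad t\,\partial_tn_8\le(8+C\varepsilon_t)n_8+Cn_3n_7/t .
\end{equation}

The first inequality says $t\,\partial_t\kappa_t^{-1}\le-(1-C\varepsilon_t)\kappa_t^{-1}+C$. Integrating gives
\begin{equation}\label{kmono}
\kappa_t\gtrsim\min\{1,(t/s)\kappa_s\},\qquad \Lambda\le s\le t\le1/J .
\end{equation}
Since $n_4\ge n_2^2$, we have $\kappa_\Lambda\gtrsim v^2/\Lambda$, and \eqref{klow} follows.

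It remains to prove the first bound in \eqref{RH}. By \eqref{n2},
\[
n_8(t)\le(T/v)^4n_4(t)\lesssim\kappa_t^{-2}t^{-2}n_4(t)^3 .
\]
So we may assume that $\kappa_t$ is below a small constant. Put $\mu_p(s)=s^{-p}n_p(s)$. Then \eqref{kmono} gives $\mu_4(s)\lesssim\mu_4(t)$ for $\Lambda\le s\le t$, and in particular $\mu_4(t)\gtrsim\Lambda^{-2}$. Inserting $n_3\le(n_2n_4)^{1/2}$ and $n_7\le n_4^{1/4}n_8^{3/4}$ into \eqref{ode} yields
\[
s\,\partial_s\mu_8^{1/4}\le C\varepsilon_s\mu_8^{1/4}+Cs^{1/2}\mu_4(t)^{3/4}.
\]
Thus $\mu_8(t)\lesssim\mu_8(\Lambda)+t^2\mu_4(t)^3$. By (C) and \eqref{poly} we have $\mu_8(\Lambda)\lesssim\Lambda^C$. Hence $\mu_8(t)\lesssim\Lambda^{C+6}t^2\mu_4(t)^3$, which is the claim.
\end{proof}

\begin{proposition}[A priori regularity]\label{prop:reg}
For all $z\in\Cp$,
\begin{equation}\label{deriv}
|m'(z)|\lesssim J^{-2/3}+\frac1{J+v^2\Lambda^{-2}}\lesssim\Big(\frac\Lambda\eta\Big)^{2/3}.
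\end{equation}
In particular, $m$ extends continuously to $\overline\Cp$, with modulus of continuity $C\delta^{1/3}|\log\delta|^{2/3}$ for small $\delta$. Moreover, if $J\le J_0$ and $T=J^{-2/3}+\beta$, then
\begin{equation}\label{arg}
|\arg(m'(z)+T)|\le\pi/2+CJ^{1/3}.
\end{equation}
\end{proposition}

\begin{proof}
If $J>J_0$, the first inequality follows from $|m'|\le1/J$. Otherwise take $t=J^{-2/3}$. Differentiating \eqref{dyson} gives $M_t'=M_t(1+m'/T+\Xi_t')M_t$. We take the trace and use \eqref{Xi} and \eqref{n2}:
\[
(m'+T)\Big(1-\frac{\avg{M_t^2}}T\Big)=T+\avg{M_t\Xi_t'M_t}=T\big(1+O(J^{1/3})\big).
\]
On the other hand,
\[
\re\Big(1-\frac{\avg{M_t^2}}T\Big)=1-\frac{n_2(t)}T+\frac2T\norm{\im M_t}_2^2\gtrsim Jt+\kappa_t .
\]
This proves \eqref{arg} and $|m'|\lesssim t+t/(Jt+\kappa_t)$. Now \eqref{klow} gives the first inequality in \eqref{deriv}. The second follows from $v\lesssim1$ and $J+v^2\Lambda^{-2}\ge J^{2/3}(v/\Lambda)^{2/3}$. Since $\Lambda\lesssim1+\log(1+1/\eta)$, integration along vertical and horizontal segments gives the modulus of continuity.
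\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coef}]
We work at finite $N$ and write $M=M_t$. The bounds with the opposite order of factors follow by replacing $z$ with $\bar z$. We use Bessel's inequality in the following form: if a real random vector $\zeta$ has covariance at most $\lambda$, then $\sum_a|\Cov(u,\zeta_a)|^2\le\lambda\Var u$. With $\zeta=\sqrt NH$, Proposition~\ref{prop:var} gives
\begin{equation}\label{bessel}
\sum_a\Gamma_a^*\Gamma_a\le t^{-2}\big(\E_t\avg{G^*G}\,M^*M+C_\eta N^{-1/2}\big).
\end{equation}
This is one of the two bounds in \eqref{crude}.

For $h>0$, apply the lower bound in \eqref{flat} at time $t+h$ and the upper bound at time $t$. Since $\im M_t$ is a martingale, we obtain
\begin{equation}\label{growth}
\E_t[M_{t+h}^*M_{t+h}]-M^*M\le\frac{h+\beta}tM^*M+o(1).
\end{equation}
Let $\zeta=\sqrt N(Y_{t+h}-Y_t)/h$. It equals $\sqrt NH$ plus independent noise, it is known at time $t+h$, and its conditional covariance is at most $1/t+1/h$. Therefore $\Gamma_a=\Cov_t(G,\zeta_a)=\Cov_t(M_{t+h},\zeta_a)$. Bessel's inequality and \eqref{growth} with $h=\sqrt t$ give
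\begin{equation}\label{sharp}
\sum_a\Gamma_a^*\Gamma_a\le t^{-1}(1+Ct^{-1/2})M^*M+o(1).
\end{equation}
This completes the proof of \eqref{crude}.

For \eqref{fine} we compute the overlap of $\Gamma$ and $\Gamma^0$. Let $Z=H-\E_tH$, $\xi=\nabla V(H)-H$ and $\xi^\circ=\xi-\E_t\xi$. Since $\E_t\nabla V_t=0$, we have $\nabla V_t=tZ+\xi^\circ$. Integration by parts, \eqref{basis} and concentration of $\avg{M^*G}$ give
\[
\E_t[\nabla V_t\,M^*G]=-\frac1N\sum_a\E_t[E_aM^*GE_aG]=-\avg{M^*M}M+o(1).
\]
Consequently
\begin{equation}\label{overlap}
\sum_a(\Gamma_a^0)^*\Gamma_a=-\frac1tM^*\E_t[ZM^*G]=\frac{\avg{M^*M}}{t^2}M^*M+\frac1{t^2}M^*\E_t[\xi^\circ M^*G]+o(1).
\end{equation}
On a unit vector $e$, with $y=Me$, the quadratic form of $M^*\E_t[\xi^\circ M^*G]$ is $\E_t(M\xi^\circ y)^*Ge$. We estimate it by a dyadic decomposition in time.

Let $t_k=2^kt$, and let $n\lesssim\Lambda$ be the first index with $t_n\ge1/J$. Write
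\[
Ge-y=\sum_{k=0}^nd_k,\qquad d_k=(M_{t_{k+1}}-M_{t_k})e\quad(k<n),\qquad d_n=(G-M_{t_n})e .
\]
Then $\E_{t_k}d_k=0$. Also $\E_t|d_k|^2\le C2^k|y|^2+o(1)$, by \eqref{growth} for $k<n$ and by \eqref{var} for $k=n$. Since $\xi$ is a $\beta$-Lipschitz function of $H$, \eqref{PI} gives
\[
\Var_{t_k}(M\xi y)\le\frac{\beta^2}{t_kN}\sum_a|ME_ay|^2\le C2^{-k}|y|^2+o(1).
\]
Here we used that $t(1-Jt)+o(1)\le\avg{M^*M}\le T+o(1)$, which follows from the trace of \eqref{flat}. By Cauchy--Schwarz, each $d_k$ contributes at most $C|y|^2+o(1)$. So, uniformly in $e$,
\[
|\E_t(M\xi^\circ y)^*Ge|\le C\Lambda|y|^2+o(1).
\]
Finally $\sum_a(\Gamma^0_a)^*\Gamma_a^0=t^{-2}\avg{M^*M}M^*M+o(1)$. Combining this with \eqref{sharp} and \eqref{overlap} yields
\[
\sum_aR_a^*R_a\le\Big(\frac{1+Ct^{-1/2}}t-\frac{\avg{M^*M}}{t^2}+\frac{C\Lambda}{t^2}\Big)M^*M+o(1).
\]
The lower bound on $\avg{M^*M}$ now gives \eqref{fine}.
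\end{proof}

\section{Singularities}

In this section we assume $\sup_zn_8(1)<\infty$, which follows from (C). We first exclude very degenerate zeros of the density.

\begin{lemma}[Decay of $J$ on the support]\label{lem:J}
There is $c>0$ such that $J(x+\ii\eta)\lesssim\eta^c$ for $x\in\supp\rho$ and small $\eta$.
\end{lemma}

\begin{proof}
By the last claim of Proposition~\ref{prop:mom}, we have $|\nabla_z(1/J)|\le2n_3(\infty)\lesssim(1+1/J)^C$ for some $C>1$. Hence $(1+1/J)^{1-C}$ is Lipschitz on $\Cp$ and extends to $\R$. If it is positive at $x\in\R$, then $v=O(\eta)$ near $x$, so $x\notin\supp\rho$. It therefore vanishes on the support, and the claim follows.
\end{proof}

\begin{proposition}[Cubic equation on every scale]\label{prop:cubic}
Let $x_0\in\partial\fS$ and $f(w)=m(x_0+w)-m(x_0)$. There is $c>0$ such that for every small $\delta$ there is a real polynomial $P_\delta$ of degree at most three with $P_\delta(0)=0$ and
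\begin{equation}\label{cubic}
|P_\delta(f(w))-w|\le\delta^{1+c},\qquad w\in\overline\Cp,\ |w|\le\delta .
\end{equation}
\end{proposition}

For a polynomial $P(\zeta)=p_1\zeta+p_2\zeta^2+p_3\zeta^3$ put $[P]_r=\max_j|p_j|r^j$. Let $\mathfrak K\subset\C$ be a compact connected set that contains $0$, and let $r=\max_{\mathfrak K}|\zeta|$. Lagrange interpolation at points of $\mathfrak K$ of modulus $0,r/3,2r/3,r$ shows that
\begin{equation}\label{interp}
\max_{\mathfrak K}|P|\sim[P]_r .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:cubic}]
We may take $x_0=0$. Note that $m(0)$ is real. In this proof $v,J,\Lambda$ are evaluated at $z=\ii\delta$. We have $\delta\lesssim J\lesssim\delta^c$ by Lemma~\ref{lem:J}, so $\Lambda\sim|\log\delta|$. Choose
\[
t=J^{-2/3},\qquad\text{so that}\qquad T\delta\sim J^{1/3}v .
\]
Write $M=M_t(z)$, and for $w\in\C\setminus\R$ put
\[
\widetilde M=M_t(w),\qquad \Theta=m(w)-m(z)+T(w-z),\qquad \Delta=\Xi_t(w)-\Xi_t(z).
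\]
Subtracting \eqref{dyson} at $z$ and at $w$ gives
\begin{equation}\label{diff}
\widetilde M=M+(\Theta/T)M\widetilde M+M\Delta\widetilde M,\qquad \norm M_2^2\le T,\quad\norm{\widetilde M}_2^2\le T .
\end{equation}
For $\delta^8\le y\le\delta$ let $\mathcal D_y=\{w:|\re w|\le\delta,\ y\le|\im w|\le\delta\}$. This set has one component in each half-plane. Given $w\in\mathcal D_y$, join $z$ to $\re w+\ii|\im w|$ by a horizontal segment followed by a vertical one. If $\im m\le r$ along this path, then \eqref{Xi} gives
\begin{equation}\label{Delta}
\norm\Delta\lesssim\Lambda r/t^2 .
\end{equation}
For $w$ in the lower half-plane we also used $\norm{\Xi_t(w)-\Xi_t(\bar w)}\le2\beta r/t^2$.

\medskip\noindent\emph{Step 1: $M$ is nearly self-adjoint.}
By Proposition~\ref{prop:reg}, $\im m(\ii\delta^8)\lesssim\delta^2$, which is much smaller than $v$. So there is a largest $y\in[\delta^8,\delta]$ with $|m(\ii y)-m(z)|=v/2$. For both $w=\ii y$ and $w=-\ii y$ we have $|\Theta|\sim v$, and \eqref{Delta} holds with $r=2v$. The trace of \eqref{diff} reads
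\[
\Theta\big(1-\avg{M\widetilde M}/T\big)=T(w-z)+O(\Lambda v/t).
\]
Therefore
\[
\frac{\norm{M^*-\widetilde M}_2^2}{2T}\le\re\big(1-\avg{M\widetilde M}/T\big)\lesssim J^{1/3}.
\]
The two choices of $\widetilde M$ are adjoints of each other, so $M_t(\ii y)$ is close to both $M^*$ and $M$. We conclude that
\begin{equation}\label{ksmall}
\kappa_t\lesssim\norm{\im M}_2^2/t\lesssim J^{1/3}.
\end{equation}

\noindent\emph{Step 2: expansion.}
Let $r(y)=\max_{w\in\mathcal D_y}|m(w)-m(z)|$, and suppose that $r(y)\le\Lambda v$. For $w\in\mathcal D_y$ we then have
\[
|\Theta|\lesssim\Lambda v,\qquad\norm{\Theta M/T}\lesssim\Lambda,\qquad\norm\Delta\lesssim\Lambda^2v/t^2 .
\]
Iterating the second term of \eqref{diff} gives
\[
\widetilde M=\sum_{k=0}^3(\Theta/T)^kM^{k+1}+(\Theta/T)^4M^4\widetilde M+\sum_{k=0}^3(\Theta M/T)^kM\Delta\widetilde M .
\]
The trace of the last sum is $O(\Lambda^5v/t)$. By \eqref{RH} and \eqref{ksmall}, the trace of the middle term is bounded by
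\[
|\Theta/T|^4\big(Tn_8(t)\big)^{1/2}\lesssim\Lambda^Cv\kappa_t^{3/2}\lesssim\Lambda^CJ^{1/2}v .
\]
Since $\avg{\widetilde M-M}=\Theta-T(w-z)$, we obtain
\[
T(w-z)=q_1\Theta+q_2\Theta^2+q_3\Theta^3+O(\Lambda^CJ^{1/2}v),
\]
with $q_1=1-\avg{M^2}/T$, $q_2=-\avg{M^3}/T^2$ and $q_3=-\avg{M^4}/T^3$. By \eqref{n2} and \eqref{ksmall},
\[
|q_1|\le1-\frac{n_2}T+\frac{2\norm M_2\norm{\im M}_2}T\lesssim J^{1/6},\qquad
|q_2|v\lesssim\kappa_t^{1/2}\lesssim J^{1/6},\qquad |q_3|v^2\lesssim\kappa_t\lesssim J^{1/6}.
\]
Since $\Theta$ differs from $m(w)-m(z)$ by $O(J^{1/3}v)$, we may replace the former by the latter within the same error. With $P(\zeta)=T^{-1}\sum_kq_k\zeta^k$ this gives
\begin{equation}\label{cub0}
w-z=P\big(m(w)-m(z)\big)+O(\Lambda^CJ^{1/6}\delta),\qquad w\in\mathcal D_y .
\end{equation}
The error is $O(\delta^{1+c})$ for some $c\in(0,1)$.

\medskip\noindent\emph{Step 3: removal of the condition on $r(y)$.}
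The function $r$ is continuous. Also $r(\delta)\lesssim v$, by $|m'(w)|\le\im m(w)/\im w$ and Harnack's inequality. Suppose that $r(y)=\Lambda v$ for some $y\ge\delta^8$. The upper component of $\mathcal D_y$ is connected, and the maximum of $|m(w)-m(z)|$ on it is at least $(\Lambda-2)v$. So \eqref{interp} and \eqref{cub0} give $[P]_{\Lambda v}\lesssim\delta$, and thus $|P(-2\ii v)|\lesssim\delta/\Lambda$. This contradicts \eqref{cub0} at $w=\bar z$. Hence \eqref{cub0} holds with $y=\delta^8$.

Between the heights $\delta^8$ and $0$ the function $m$ changes by $O(\delta^2)$, and $|P'|\lesssim1$ on the relevant disc. So \eqref{cub0} extends to the real axis from both sides, with error $O(\delta^{1+c})$. Subtracting its value at $w=0$ gives a complex cubic polynomial $\widehat P$ with $\widehat P(0)=0$ and
\[
\widehat P(f(w))=w+O(\delta^{1+c}),\qquad \widehat P\big(\overline{f(w)}\big)=\bar w+O(\delta^{1+c})
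\]
for $w\in\overline\Cp$ with $|w|\le\delta$. Define $P_\delta$ by taking the real parts of its coefficients. Then \eqref{cubic} holds after decreasing $c$.
\end{proof}

The polynomials on neighbouring scales must nearly agree. This forces one monomial to dominate, as the next lemma states. It is proved in Appendix~\ref{app:iter}.

\begin{lemma}[Selection of the degree]\label{lem:iter}
Let $f$ be continuous near $0$ in $\overline\Cp$ with $f(0)=0$, and suppose that the conclusion of Proposition~\ref{prop:cubic} holds for $f$. Then there are $j\in\{1,2,3\}$, $p\in\R\setminus\{0\}$ and $\gamma>0$ such that
\[
p\,f(w)^j=w+O(|w|^{1+\gamma}).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The density exists and is continuous by Proposition~\ref{prop:reg}. Let $x_0\in\partial\fS$, and again take $x_0=0$. By Lemma~\ref{lem:iter} and continuity,
\begin{equation}\label{branch}
m(w)-m(0)=\zeta\,|p|^{-1/j}w^{1/j}+O(|w|^{1/j+\gamma}),
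\end{equation}
with the principal root and a fixed number $\zeta$ satisfying $\zeta^{2j}=1$. We may assume $\gamma<1$. If $j=1$, then $J(\ii\delta)\sim1$, which contradicts Lemma~\ref{lem:J}.

\medskip\noindent{\scshape Cusp:} Let $j=3$. Positivity of $\im m$ leaves $\zeta\in\{1,e^{\ii\pi/3},e^{2\ii\pi/3}\}$. On any ray inside $\Cp$ we may differentiate \eqref{branch} by Cauchy's estimate. There $J\sim|w|^{2/3}$ and $|m'|\sim1/J$, so \eqref{arg} gives $|\arg m'|\le\pi/2+o(1)$ as $w\to0$.

If $\zeta=1$, then $\arg m'\to-5\pi/9$ on the ray $\arg w=5\pi/6$. If $\zeta=e^{2\ii\pi/3}$, then $\arg m'\to5\pi/9$ on the ray $\arg w=\pi/6$. Both are impossible, so $\zeta=e^{\ii\pi/3}$. The imaginary part of \eqref{branch} on the real axis is then the cusp expansion, with the same constant on both sides.

\medskip\noindent{\scshape Edge:} Let $j=2$. Then $\zeta\in\{1,\ii\}$, and after replacing $H$ by $-H$ if necessary, $\zeta=1$. Now \eqref{branch} gives the square root expansion for $x<0$. We must show that the density vanishes exactly for small $x>0$. At the point $x+\ii\eta$ put
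\[
h=\eta^2Jn_4(\infty)=\tfrac12(1-J\re m').
\]
Let $\eta_0=x^{1+\gamma/2}$. By \eqref{branch} and Cauchy's estimate, both $1/J$ and $m'$ at $x+\ii\eta_0$ equal $\frac12|px|^{-1/2}(1+O(x^{\gamma/2}))$. Thus at this point $h\lesssim x^{\gamma/2}$ and $\Lambda\sim|\log x|$.

We have $\partial_\eta n_k(\infty)=-k\eta\,n_{k+2}(\infty)$. Together with $n_6^2\le n_4n_8$ and \eqref{RH}, this gives for $\eta\le\eta_0$
\[
\eta\,\partial_\eta\log J=2h,\qquad
\eta\,\partial_\eta\log h\ge2-4\eta^2\frac{n_6(\infty)}{n_4(\infty)}\ge2-C\Lambda^Ch .
\]
Decrease $\eta$ from $\eta_0$. As long as $C\Lambda^Ch\le1$, these relations imply $h\le h(\eta_0)\eta/\eta_0$ and $J\ge e^{-2h(\eta_0)}J(\eta_0)$. For small $x$ these two bounds give $C\Lambda^Ch\le1/2$, so they persist down to $\eta=0$. Hence $J$ does not tend to zero, and $x\notin\supp\rho$ by Lemma~\ref{lem:J}.

\medskip\noindent{\scshape Finiteness:} In both cases $x_0$ is isolated in $\partial\fS$. This set is compact, so it is finite.

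\medskip\noindent{\scshape H\"older continuity:} It suffices to show $|m'(w)|\le C\eta^{-2/3}$ for small $\eta=\im w$. Here constants may depend on $\rho$. Away from $\partial\fS$, either $w$ is separated from the support, or $v\gtrsim1$ and \eqref{deriv} applies.

Near $x_0=0$ put $\delta=|w|$. Cauchy's estimate and \eqref{branch} give
\[
|m'(w)|\lesssim\delta^{1/j-1}+\delta^{1/j+\gamma}/\eta .
\]
This suffices if $\eta^{1/3}\ge\delta^{1/j+\gamma}$. Otherwise $\eta$ is much smaller than $\delta$, and there are two cases. If $\re w\in\fS$, then $v\sim\delta^{1/j}\ge\eta^{1/(3+3j\gamma)}$. So $\Lambda^2/v^2\lesssim\eta^{-2/3}$, and \eqref{deriv} applies. If $\re w$ lies in a gap, then $\operatorname{dist}(w,\supp\rho)\sim\delta$, so $|m'(w)|\lesssim1/J(\ii\delta)\sim\delta^{-1/2}$. This completes the proof.
\end{proof}

The next proof extends the band mass formula of \cite{AltEK} to our setting. The signature of the expected resolvent determines the mass to the left of any zero of the density.

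\begin{proof}[Proof of Theorem~\ref{thm:sym}]
All matrices $M(z)$ lie in the commutant. Their images in $\cA$ therefore lie in one finite dimensional subspace, on which $\norm\cdot_8$ and $\norm\cdot_2$ are equivalent. So $\sup_zn_8(1)<\infty$ by \eqref{n2}, and the proof of Theorem~\ref{thm:main} applies.

Let $\rho(x)=0$ and $z=x+\ii\eta$. By H\"older continuity and $v\le1/\eta$, we have $\int_0^\infty v\,\dd\eta/\eta<\infty$. Also $\Xi_t(z)\to-\E_tH$ as $\eta\to\infty$. By \eqref{dyson} and \eqref{Xi}, the limit
\[
D_t=\lim_{\eta\downarrow0}M_t(z)^{-1}=\E_tH-x+O(1/t)
\]
exists in norm and is self-adjoint. In particular $\norm{D_t}\le1/(2c)$ for some $c>0$ and all $t$. For fixed $t$, \eqref{poly} bounds $\norm{M_t(z)}_4$ uniformly in $\eta$. The identity $X-Y=X(Y^{-1}-X^{-1})Y$ then shows that $M_t(z)$ converges in $\norm\cdot_2$. Its limit is the self-adjoint operator $D_t^{-1}$, which has no spectrum in $(-2c,2c)$.

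Let $\phi$ be smooth, equal to $1$ on $(-\infty,-c]$ and to $0$ on $[c,\infty)$. Let $\chi\ge0$ be Lipschitz, equal to $1$ on $[-c,c]$ and supported in $(-2c,2c)$. The divided difference of $\phi'$ at $\lambda,\lambda'$ is $O(\chi(\lambda)+\chi(\lambda'))$. So \eqref{ito} and \eqref{crude} give
\[
|\partial_t\avg{\phi(\re M_t)}|\lesssim\norm{\chi(\re M_t)}_2\,n_4(t)^{1/2}.
\]
As $\eta\downarrow0$, the right side tends to zero, and it is bounded on compact time intervals. Hence $\avg{\mathbf 1(D_t<0)}$ does not depend on $t$. As $t\to\infty$ we have $D_t\to H-x$ in $\norm\cdot_2$ by \eqref{PI}. Since $\rho$ has no atoms, it follows that
\[
\rho\big((-\infty,x)\big)=\avg{\mathbf 1(D_1<0)}.
\]
For an irreducible group $M(z)$ is scalar. For the permutation group it is scalar up to a matrix of rank one, which vanishes in $\cA$. In both cases $D_1$ is scalar. So every zero of the density has mass $0$ or $1$ to its left, and $\fS$ is an interval.
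\end{proof}

For the last theorem we use a moving barrier, an idea from \cite{BSS} that was applied to stochastic localization in \cite{LV}.

\begin{proof}[Proof of Theorem~\ref{thm:out}]
We work at finite $N$. Let $\operatorname{dist}(x,\supp\rho)\ge d$, and put
\[
L_1=4+\frac2d+\sup_w\limsup_N\norm{M(w)},\qquad L_t=L_1e^{13d^{-2}(1-1/t)},\qquad \eta=\frac1{2L_\infty}.
\]
Let $z=x+\ii\eta$. Let $\lambda_k$ be the eigenvalues of $\bM_t$, which are symmetric about zero. Put $w_{kl}=\sum_a|(\mathbf\Gamma_a)_{kl}|^2$ in an eigenbasis, and $K_t=\E_t\avg{G^*G}$. By \eqref{bessel} at $z$ and $\bar z$, and by Bessel's inequality with \eqref{PI},
\begin{equation}\label{wkl}
\sum_lw_{kl}\le t^{-2}(K_t\lambda_k^2+C_\eta N^{-1/2}),\qquad w_{kl}\le C_\eta t^{-2}N^{-1}.
\end{equation}
Let $\theta_t$ be the fraction of the $\lambda_k$ that exceed $1+1/d$. By convexity $\theta_t\le\E_t\avg{(\mathbf G-1/d)_+}$, and the mean of the right side tends to zero. Also $1/J\le d^{-2}$. By Doob's inequality there are numbers $\epsilon_N\to0$ such that, with probability tending to one,
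\begin{equation}\label{good}
K_t<2d^{-2}\quad\text{and}\quad\E_t\avg{(\mathbf G-1/d)_+}<\epsilon_N\qquad\text{for all }t\ge1 .
\end{equation}

For $s<0$ let $g(s)=(1+s)_+^3/|s|$, and put $\Phi_t=\avg{g(\bM_t-L_t)}$ and $\Psi_t=\avg{g'(\bM_t-L_t)}$. For large $N$ we have $\Phi_1=0$. Stop the process when \eqref{good} fails or when $\Phi_t$ reaches a small constant $c_0$. Since $g$ blows up at $0$, we have $\norm{M_t}<L_t$ up to this time. We estimate the drift of $\Phi_t$ by \eqref{ito} and \eqref{wkl}. It has three parts.

The motion of the barrier contributes $-13d^{-2}L_tt^{-2}\Psi_t$.

A pair with $\lambda_l\le L_t/2$ contributes only if $\lambda_k>L_t-1$, and then $\lambda_k-\lambda_l\ge L_t/4$. For large $N$ these pairs, in both orders, contribute at most $12d^{-2}L_tt^{-2}\Psi_t$.

In the remaining pairs both eigenvalues exceed $1+1/d$. Since $0\le g''(s)\le2|s|^{-3}$, the divided difference of $g'$ at $s,s'$ is at most $s^{-2}|s'|^{-1}+s'^{-2}|s|^{-1}$. Also $s^{-2}\lesssim1+g'(s)$ and $|s|^{-1}\lesssim1+g(s)$. So these pairs contribute at most $C_\eta t^{-2}(\theta_t+\Psi_t)(\theta_t+\Phi_t)$.

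If $c_0$ is small, depending on $d$ and $\eta$, the total drift is at most $\epsilon_Nt^{-2}$. Hence the stopped process reaches $c_0$ with probability at most $\epsilon_N/c_0$. Letting $t\to\infty$, we get $\norm{G(z)}\le L_\infty$ with probability tending to one. On this event $H$ has no eigenvalue in $[x-\eta,x+\eta]$. Since $\eta$ does not depend on $x$ and $\mathbb P(\norm H>C)\to0$, a finite covering finishes the proof.
\end{proof}

\appendix
\section{Reduction of dimension}\label{app:needle}

\begin{proof}[Proof of Lemma~\ref{lem:needle}]
We may assume $\int f\,\dd\mu=0$. Fix a closed ball containing the support of $\mu$. Let $\mathcal F$ be the set of $s$-convex measures $\nu$ on this ball with $\int f\,\dd\nu=0$. By Borell's theorems \cite{Borell}, the probability measures that have a log-concave density on some affine subspace form a weakly closed class. Applying this to the normalizations of $e^{sN(H,H)/2}\nu$ shows that $\mathcal F$ is weakly compact. Choose $\nu\in\mathcal F$ whose barycenter has maximal Euclidean norm.

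Suppose that the support of $\nu$ has dimension at least $D+1$. Let $H_0$ be a point in its relative interior. Let $\theta$ range over the unit sphere of a $(D+1)$-dimensional space of directions in its affine hull. The map
\[
\theta\mapsto\int_{(H-H_0,\theta)\ge0}f\,\dd\nu\in\R^D
\]
is continuous and odd, so it has a zero by the Borsuk--Ulam theorem. The normalized restrictions of $\nu$ to the two corresponding half-spaces belong to $\mathcal F$. Their barycenters are distinct, and the barycenter of $\nu$ lies strictly between them. This contradicts maximality.
\end{proof}

\section{Selection of the degree}\label{app:iter}

\begin{proof}[Proof of Lemma~\ref{lem:iter}]
Let $L$ be large and $\delta_k=L^{-k}$. Put $r_k=\max_{|w|\le\delta_k}|f(w)|$, and write $P_k=P_{\delta_k}=\sum_ip_{i,k}\zeta^i$. For large $k$, \eqref{cubic} and \eqref{interp} give
\[
[P_k]_{r_k}\sim\delta_k,\qquad[P_k]_{r_{k+1}}\sim\delta_{k+1},\qquad[P_{k+1}-P_k]_{r_{k+1}}\lesssim\delta_k^{1+c},
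\]
with constants independent of $L$. The first two relations show that $q_k=r_{k+1}/r_k$ satisfies $L^{-1}\lesssim q_k\lesssim L^{-1/3}$. Fix $L$ so that $q_k\le1/4$. From now on constants may depend on $L$. With $a_{i,k}=|p_{i,k}|r_k^i/\delta_k$ and $\epsilon_k=\delta_k^c$ we have
\begin{equation}\label{rec}
\max_ia_{i,k}\sim1,\qquad a_{i,k+1}=Lq_k^ia_{i,k}+O(\epsilon_k).
\end{equation}

Let $j$ be the smallest index for which $a_{j,k}$ does not decay exponentially in $k$. When $a_{j,k}\ne0$ put $u_k=\max_{i>j}a_{i,k}/a_{j,k}$, with $u_k=0$ if $j=3$. For large $k$ we have $1/a_{j,k}\sim1+u_k$. By the choice of $j$, the quantity $\epsilon_k(1+u_k)$ tends to zero along a subsequence. Whenever it is small enough, \eqref{rec} gives
\[
u_{k+1}\le u_k/3+C\epsilon_k(1+u_k)\le u_k/2+C\epsilon_k .
\]
For large $k$ this implies $\epsilon_{k+1}(1+u_{k+1})\le\epsilon_k(1+u_k)$. So the recursion holds for all large $k$, and $u_k$ decays exponentially.

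It follows that $a_{j,k}\sim1$, while $a_{i,k}$ decays exponentially for $i\neq j$. The bound on $P_{k+1}-P_k$ now gives $p_{j,k+1}/p_{j,k}=1+O(\epsilon_k)$. Hence $p_{j,k}$ converges exponentially fast to a real number $p\ne0$. The claim follows from \eqref{cubic} with $\delta=\delta_k$, where $\delta_{k+1}<|w|\le\delta_k$.
\end{proof}

\end{document}
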